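\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\def \R{\mathbb{R}}
\def \Om{\Omega}
\def \Omb{\overline{\Omega}}
\def \dOm{\partial\Omega}
\def \grad{\nabla}
\def \s{\sigma}
\def \e{\varepsilon}
\def \E{\mathcal{E}}
\def \V{\mathcal{V}}
\def \Av{\operatorname{Av}}
\def \Re{\operatorname{Re}}
\def \Im{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}

\title[Disjoint Data for Lipschitz Conductivities]{Disjoint Data for the Calder\'on Problem with Lipschitz Conductivities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in dimensions three and higher, a Lipschitz conductivity is determined by applying voltages on the open back face of the boundary and measuring currents on the open front face, as seen from almost any point outside the convex hull. These sets are disjoint, no open piece of either can be dropped, and the boundary values of the conductivity are not assumed known. The proof shifts a boundary Carleman estimate to a negative Sobolev norm, as in work of Chung, and does so up to the set where the two faces meet. This is combined with an averaging argument that works for logarithmic weights.
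\end{abstract}

\maketitle

\section{Introduction}

Let $\Om\subset\R^n$, $n\geq3$, be a bounded connected open set with smooth boundary and outer unit normal $\nu$. Given a positive Lipschitz function $\gamma$ on $\Omb$, define the Dirichlet-to-Neumann map $\Lambda_\gamma$ by
\[
\langle \Lambda_\gamma f,k\rangle=\int_\Om \gamma\grad u\cdot\grad v\,dx,
\]
where $u,v\in H^1(\Om)$ have traces $f,k$ and $\operatorname{div}(\gamma\grad u)=0$. Calder\'on's problem \cite{C} is to recover $\gamma$ from $\Lambda_\gamma$. Uniqueness is due to Sylvester and Uhlmann \cite{SU} for smooth conductivities, to Haberman and Tataru \cite{HT} for $C^1$ conductivities, and to Caro and Rogers \cite{CR} for Lipschitz ones. Rougher classes are treated in the recent preprints \cite{CJLT,L}.

In the partial data problem, $f$ is supported in a set $\Gamma_D$ and $\Lambda_\gamma f$ is measured on a set $\Gamma_N$. Following \cite{BU}, Kenig, Sj\"ostrand and Uhlmann \cite{KSU} proved uniqueness for $C^2$ conductivities with known boundary values, when these sets are neighbourhoods of the closed back and front faces defined below. With unrestricted inputs, the regularity was lowered to about $3/2$ derivatives in \cite{Kn,Z,R,KU}. Krupchyk and Uhlmann observe in \cite[Remark 3]{KU} that the averaging methods of \cite{HT,CR} rely on linear weights, so that going further seems to need a new approach. The problem with $\Gamma_D=\Gamma_N$ an arbitrary open set has recently been solved for smooth conductivities in \cite{O}; see \cite{FK} for a second proof and for the $C^{1,1}$ case. In all of these results $\Gamma_D$ and $\Gamma_N$ overlap.

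Less is known when $\Gamma_D$ and $\Gamma_N$ are disjoint, which is the third of the basic cases listed in the survey \cite{KS2}. There is a two-dimensional uniqueness theorem in \cite{IUY}, there are counterexamples in \cite{DKN}, and there are stability estimates for Schr\"odinger operators in \cite{S}. The closest result to ours is due to Kenig and Salo \cite[Theorem 2.3]{KS1}. It recovers a continuous potential from data on the two open faces, when the rest of the boundary has measure zero. For Calder\'on's problem this covers $C^2$ conductivities with known boundary values.

The purpose of this paper is to prove uniqueness from the same disjoint sets for Lipschitz conductivities, with no information about their boundary values. For $x_0$ outside the convex hull of $\Omb$, define
\begin{align*}
\dOm_\pm&=\{x\in\dOm : \pm(x-x_0)\cdot\nu(x)>0\},\\
\Sigma&=\{x\in\dOm : (x-x_0)\cdot\nu(x)=0\}.
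\end{align*}
We call $x_0$ \emph{regular} if $0$ is a regular value of $(x-x_0)\cdot\nu$ on $\dOm$, and the set
\[
\Sigma_1=\{x\in\Sigma : x-x_0 \text{ is tangent to }\Sigma\}
\]
is either empty or a smooth submanifold of dimension $n-3$. For every $\Om$, almost every point outside the convex hull is regular. If $\Om$ is convex with positive curvature, all of them are (Lemma \ref{generic}).

\begin{theorem}\label{main}
Let $x_0$ be regular, and let $\gamma_1,\gamma_2$ be positive Lipschitz functions on $\Omb$. Suppose
\[
\Lambda_{\gamma_1}f|_{\dOm_-}=\Lambda_{\gamma_2}f|_{\dOm_-}\qquad\text{for all } f\in C_0^\infty(\dOm_+).
\]
Then $\gamma_1=\gamma_2$.
\end{theorem}

Since $\Lambda_\gamma$ is symmetric, the two faces may be exchanged. In a ball, for example, one may apply voltages on an arbitrarily small cap and measure only outside it.

No open piece can be removed from the two faces, because of the gauge invariance found in \cite{DKN}. Indeed, suppose $\Gamma_D\subset\dOm_+$ and $\Gamma_N\subset\dOm_-$ together miss a nonempty open subset of $\dOm$. Choose a nonconstant positive harmonic function $c\in C^\infty(\Omb)$ equal to $1$ on $\Gamma_D\cup\Gamma_N$. Then $\operatorname{div}(c^2\grad u)=0$ exactly when $cu$ is harmonic, so $c^2$ and $1$ have the same data. We make no claim about other pairs of disjoint sets.

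To state the two main ingredients we need some notation. We may assume $x_0=0$ and $\Omb\subset\{x_n>0\}$. Set $t=\log|x|$. From now on, gradients, Laplacians, distances and measures refer to the product metric
\[
|x|^{-2}dx^2=dt^2+g_{S^{n-1}},
\]
and dot products are complex bilinear. Fix $d\in C^\infty(\Omb)$, with $0<d\leq1$ in $\Om$, which agrees near $\dOm$ with the distance to $\dOm$. For a small parameter $h>0$, put
\[
m=-\partial_td,\qquad \partial_d=\grad d\cdot\grad,\qquad \s=\frac{h}{d+h}.
\]
Then $m=\partial_\nu t$ on the boundary, and $\dOm_\pm=\{\pm m>0\}\cap\dOm$. We write $\|\cdot\|$ for the $L^2$ norm. Unless we say otherwise, $\|u\|_{H^1}^2=\|u\|^2+\|h\grad u\|^2$, and $H^{-1}$ is the dual of $H^1_0$ with this norm. Let $V_\pm$ be the space of $u\in H^1(\Om)$ whose trace lies in the $H^{1/2}$ closure of $C_0^\infty(\dOm_\pm)$. It is preserved by multiplication by Lipschitz functions.

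By a \emph{potential} we mean a functional
\[
Q(\phi)=\int_\Om (W\cdot\grad\phi+W_0\phi)\,dV,\qquad \phi\in W^{1,1}(\Om),
\]
with $W$ and $W_0$ bounded. It satisfies
\begin{equation}\label{Qbound}
|Q(uv)|\lesssim h^{-1}\|u\|_{H^1}\|v\|_{H^1}.
\end{equation}
Set $B_Q(u,v)=\int_\Om\grad u\cdot\grad v\,dV+Q(uv)$, and define the conjugated forms
\begin{align*}
B_Q^\pm(r,w)&=h^2B_Q(e^{\pm t/h}r,e^{\mp t/h}w)\\
&=\int_\Om(h\grad r\pm r\grad t)\cdot(h\grad w\mp w\grad t)\,dV+h^2Q(rw).
\end{align*}
The first ingredient is the following Carleman estimate, for which $x_0$ need not be regular.

\begin{theorem}\label{carleman}
Let $Q$ be a potential. There exists $h_0>0$ such that for $0<h<h_0$ and $w\in H^1_0(\Om)$,
\begin{multline}\label{carl}
h\|w\|_{H^1}+h^{1/2}\|\s^2w\|_{H^1}+\|(h^2\Delta+1)w\|_{H^{-1}}\\
\lesssim\|w\|_\pm:=\sup_{0\neq r\in V_\pm}\frac{|B_Q^\pm(r,w)|}{\|r\|_{H^1}}.
\end{multline}
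\end{theorem}

The second is a family of complex geometrical optics (CGO) solutions. Given a unit vector $\omega$ with $\omega_n=0$, let $s$ be the angle between $x$ and $\omega$, and put $z=t+is$. Then $\grad z\cdot\grad z=0$. An \emph{amplitude} is a function $a\in C^\infty(\Omb)$ which vanishes to sixth order on $\Sigma$ and solves
\begin{equation}\label{transport}
2\grad z\cdot\grad a+(\Delta z)a=0.
\end{equation}
Let $(y,d)$, $y\in\dOm$, be boundary normal coordinates on a collar, and let $\chi(d)$ be a cutoff supported in the collar and equal to $1$ near $d=0$. For either sign, the \emph{boundary layer} of $a$ is
\begin{equation}\label{layer}
\ell=\chi(d)\,(1_{\dOm_\mp}a)(y)\,e^{-\kappa(y)d/h},\qquad \kappa=\mp2\partial_\nu z.
\end{equation}
Note that $\Re\kappa=2|m|$ on $\dOm_\mp$. Finally, let
\[
\Av_\eta e=\frac1{|\log\eta|}\int_\eta^{h_0}e(h)\,\frac{dh}h.
\]
A quantity depending on $h$ is \emph{negligible} if its modulus is bounded by a measurable function $e(h)$ with $\Av_\eta e\to0$ as $\eta\to0$.

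\begin{prop}\label{cgo}
Let $x_0$ be regular, $Q$ a potential and $a$ an amplitude. For $0<h<h_0$ there exists
\[
v=e^{\pm z/h}(a-\ell+r)\in V_\pm
\]
such that $B_Q(v,w)=0$ for all $w\in H^1_0(\Om)$, and
\begin{enumerate}
\item[(i)] $h^{-1}\|r\|_{H^1}^2$ is negligible;
\item[(ii)] $Q'(a'r)$ is negligible for every potential $Q'$ and every $a'\in C^\infty(\Omb)$.
\end{enumerate}
\end{prop}

The idea behind Theorem \ref{carleman} comes from Chung \cite{Ch1,Ch2}. He lowers the Sobolev indices in a boundary Carleman estimate, using operators that preserve the boundary condition, and obtains $H^1$ solutions with prescribed boundary behaviour by duality. The interior version of this shift is in \cite{ST}. Chung's operators are built where the boundary is transverse to the gradient of the weight, so they are not available at $\Sigma$. We use a Dirichlet resolvent in their place, somewhat as in \cite{IP}, and we control the remaining boundary term with a test function in $V_\pm$.

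Averaging over the parameters of CGO solutions is the idea of \cite{HT}. Here we average only in $h$. After conjugation by $e^{is/h}$, the symmetric part of the operator is $h$ times a linear function of $h$ with positive slope. This lets us replace Fourier analysis by spectral averaging, as in \cite{Ka,CH}.

Section 2 deduces Theorem \ref{main} from Proposition \ref{cgo}. Section 3 contains estimates near the boundary, which are used in Section 4 to prove Theorem \ref{carleman}. The averaging estimates are in Section 5, and the CGO solutions are constructed in Section 6.

\section{Proof of Theorem \ref{main}}

\subsection{Amplitudes and Layers}

\begin{lemma}\label{generic}
Almost every point outside the convex hull of $\Omb$ is regular. If $\Om$ is convex with positive curvature, every such point is regular.
\end{lemma}

\begin{proof}
We use the Euclidean metric in this proof. Let $\mathrm{II}$ be the second fundamental form of $\dOm$. At $x\in\Sigma$ the vector $v=x-x_0$ is tangent to $\dOm$, and the differential of $(x-x_0)\cdot\nu$ is $\mathrm{II}(v,\cdot)$. So where this is nonzero, $\Sigma_1$ is defined by $\mathrm{II}(v,v)=0$. This proves the second claim.

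The map $(x,v)\mapsto x-v$ from $T\dOm$ to $\R^n$ is a submersion exactly where $\mathrm{II}(v,\cdot)\neq0$. In that open set, $\mathrm{II}(v,v)=0$ defines a smooth hypersurface, of dimension $2n-3$. Any $x_0$ outside the convex hull which is a regular value both of the map and of its restriction to this hypersurface is regular. Now apply Sard's theorem.
\end{proof}

Given $\omega$, write $x=e^t(\omega\cos s+\theta\sin s)$, where $\theta\perp\omega$ is a unit vector with $\theta_n>0$. Then
\[
dV=J\,dt\,ds\,d\theta,\qquad J=\sin^{n-2}s,\qquad \grad z=\partial_t+i\partial_s.
\]
The solutions of \eqref{transport} are the functions $J^{-1/2}G(z,\theta)$ with $G$ holomorphic in $z$. Hence any two amplitudes satisfy
\begin{equation}\label{two}
\grad z\cdot(a_1\grad a_2-a_2\grad a_1)=0,\qquad \operatorname{div}(a_1a_2\grad z)=0.
\end{equation}
We call the half-planes $\{\theta=\text{const}\}$ \emph{leaves}. The slice of $\Om$ in a leaf is denoted $\Om_\theta$, and is viewed as a subset of the $z$-plane.

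\begin{lemma}\label{amps}
For almost every $\omega$ there is a compact set $C_\omega$ of values of $\theta$, whose $\e$-neighbourhood has measure $O(\e)$, with the following properties. Let $\theta_0\notin C_\omega$.
\begin{enumerate}
\item[(a)] The leaves with $\theta$ near $\theta_0$ are transverse to $\dOm$, and meet $\Sigma$ in finitely many points $z_j(\theta)$ depending smoothly on $\theta$.
\item[(b)] Let $G(z)$ be rational with no poles in $\overline{\Om_{\theta_0}}$, and let $b(\theta)$ be smooth and supported sufficiently near $\theta_0$. There are amplitudes $a_1^\e,a_2^\e$ such that $a_1^\e a_2^\e\to J^{-1}bG$ in $W^{1,1}(\Om)$, and boundedly and pointwise on $\Omb\setminus\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Sigma_\omega=\{x\in\Sigma:\omega\cdot\nu=0\}$, with the Euclidean normal and dot product. On $\Sigma$ we have $x\cdot\nu=0$ and $x_n>0$, so $\nu$ is not parallel to $e_n$. Thus $0$ is a regular value of $(x,\omega)\mapsto\omega\cdot\nu$ on $\Sigma\times S^{n-2}$. By Sard's theorem, for almost every $\omega$ the set $\Sigma_\omega$ is empty or a compact manifold of dimension $n-3$. Put $C_\omega=\theta(\Sigma_1\cup\Sigma_\omega)$. This is a smooth image of compact manifolds of dimension $n-3$ in a space of dimension $n-2$, which gives the measure bound.

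The leaf through $x$ is spanned by $x$ and $\omega$. So it is transverse to $\dOm$ at $x$ unless $x\in\Sigma_\omega$. At a point of $\Sigma\setminus(\Sigma_1\cup\Sigma_\omega)$, its intersection with $T_x\dOm$ is $\R x$, which is not tangent to $\Sigma$. Hence $\theta|_\Sigma$ is a local diffeomorphism there, and (a) follows by compactness.

Let $n_j(\theta)\in\mathbb{C}$ be the outer unit normal to $\Om_\theta$ at $z_j(\theta)$. For small $\e$ we have $|z-z_j-\e n_j|\gtrsim|z-z_j|+\e$ on $\overline{\Om_\theta}$. The function
\[
G_\e=\prod_j\left(\frac{z-z_j}{z-z_j-\e n_j}\right)^6
\]
is therefore uniformly bounded and tends to $1$ off $\Sigma$. Also $|\grad G_\e|\lesssim\sum_j\e(|z-z_j|+\e)^{-2}$, which has integral $O(\e|\log\e|)$. Take $a_1^\e=J^{-1/2}bGG_\e$ and $a_2^\e=J^{-1/2}\tilde bG_\e$, where $\tilde b(\theta)$ is a cutoff near $\theta_0$ equal to $1$ on the support of $b$.
\end{proof}

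Since $x_0$ is regular, $|m|$ is comparable on $\dOm$ to the distance from $\Sigma$. So $1_{\dOm_\mp}a$ is $C^5$ on $\dOm$, and its derivatives of order $j\leq5$ are $O(|m|^{6-j})$. From $|m|^je^{-2|m|d/h}\lesssim\s^j$ we get
\begin{equation}\label{lbounds}
|\ell|\lesssim\s^6,\qquad \grad\ell=-h^{-1}\kappa\ell\grad d+O(\s^5),\qquad \|\ell\|_{H^1}\lesssim h^{1/2}.
\end{equation}
If $\psi$ is bounded, and $\psi(y,d)$ is taken to be zero beyond the collar, the substitution $d=h\tau$ gives
\begin{equation}\label{lint}
\frac1h\int_\Om\kappa\ell\psi\,dV=\int_{\dOm_\mp}a(y)\int_0^\infty\psi(y,h\tau)\kappa e^{-\kappa\tau}\,d\tau\,dS+O(h).
\end{equation}
If $\psi$ is Lipschitz on $\Omb$, the right side is $\int_{\dOm_\mp}a\psi\,dS+O(h)$.

\subsection{The Boundary Values}

Replacing $\gamma_j$ by $|x|^{n-2}\gamma_j$, we may suppose that $\Lambda_{\gamma_j}$ is defined using the product metric. Put
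\[
W_j=\tfrac12\grad\log\gamma_j,\qquad Q_j(\phi)=\int_\Om(-W_j\cdot\grad\phi+|W_j|^2\phi)\,dV,
\]
so that
\begin{equation}\label{liouville}
\int_\Om\gamma_j\grad(\gamma_j^{-1/2}u)\cdot\grad(\gamma_j^{-1/2}v)\,dV=B_{Q_j}(u,v).
\end{equation}
Given amplitudes $a_1,a_2$, apply Proposition \ref{cgo} to $Q_1$ and $Q_2$ with opposite signs. This gives
\[
v_1=e^{z/h}c_1\in V_+,\qquad v_2=e^{-z/h}c_2\in V_-,\qquad c_j=a_j-\ell_j+r_j.
\]
Then $u_j=\gamma_j^{-1/2}v_j$ solves the $j$th conductivity equation, with $u_1\in V_+$ and $u_2\in V_-$. By the hypothesis, density and symmetry,
\begin{equation}\label{data}
\langle\Lambda_{\gamma_1}u_1,u_2\rangle=\langle\Lambda_{\gamma_2}u_2,u_1\rangle.
\end{equation}
That is, $\int(\gamma_1-\gamma_2)\grad u_1\cdot\grad u_2\,dV=0$. Let $f=\frac12\log(\gamma_1/\gamma_2)$ and $\beta=e^f-e^{-f}$. Multiplying the last identity by $h$ and expanding, we get
\begin{multline*}
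0=\int_\Om\beta\grad z\cdot(c_1\grad c_2-c_2\grad c_1)\,dV+\int_\Om\beta(\grad z\cdot\grad f)c_1c_2\,dV\\
+h\int_\Om\beta(\grad c_1-c_1W_1)\cdot(\grad c_2-c_2W_2)\,dV.
\end{multline*}

Every term containing a remainder is negligible. Indeed, by Cauchy--Schwarz, $h^{-1/2}\|r_j\|_{H^1}$ is negligible. A term pairing $r_j$ with a layer or a remainder is bounded by $h^{-1}$ times the product of their $H^1$ norms. A term pairing $r_j$ with an amplitude is $O(\|r_j\|_{H^1})$, except when $\grad r_j$ appears in the first integral. In that case we integrate by parts and use $\|r_j\|_{L^2(\dOm)}\lesssim h^{-1/2}\|r_j\|_{H^1}$.

The layers $\ell_1$ and $\ell_2$ live over different faces, so their products vanish. By \eqref{two}, \eqref{lbounds} and \eqref{lint}, the remaining terms of the first integral equal
\[
\int_{\dOm_-}\beta\,a_1a_2\,\partial_\nu z\,dS-\int_{\dOm_+}\beta\,a_1a_2\,\partial_\nu z\,dS+O(h).
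\]
Since $\beta\grad f=\grad(e^f+e^{-f}-2)$, those of the second equal
\[
\int_{\dOm}(e^f+e^{-f}-2)\,a_1a_2\,\partial_\nu z\,dS+O(h).
\]
Those of the third are $O(h)$. Averaging in $h$, we obtain
\begin{equation}\label{bdry}
\int_{\dOm}\Psi\,a_1a_2\,\partial_\nu z\,dS=0,\qquad\text{where }\Psi=e^{\mp f}-1\text{ on }\dOm_\pm.
\end{equation}

Fix $\omega$ as in Lemma \ref{amps}, and $\theta_0\notin C_\omega$. For smooth $\psi$ supported near this leaf, the divergence theorem in $\Om$ and in the slices gives
\[
\int_{\dOm}\psi J^{-1}\partial_\nu z\,dS=-i\int\Big(\oint_{\partial\Om_\theta}\psi\,dz\Big)d\theta.
\]
This is an equality of measures, so it also holds for bounded Borel $\psi$. Use the amplitudes of Lemma \ref{amps} in \eqref{bdry} and let $\e\to0$. Since $b$ is arbitrary and the contour integral is continuous in $\theta$,
\[
\oint_{\partial\Om_{\theta_0}}\Psi G\,dz=0
\]
for every rational $G$ with no poles in $\overline{\Om_{\theta_0}}$. The slice is bounded by finitely many smooth closed curves. So by Mergelyan's theorem the same holds for all $G$ holomorphic in the slice and continuous on its closure.

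Take $G=2\partial_z\zeta$, where $\zeta$ is the harmonic extension of an arbitrary smooth real function on $\partial\Om_{\theta_0}$. Since $\Psi$ is real, the real part of the identity is $\oint\Psi\,d\zeta=0$. Thus $\Psi$ is constant on each boundary curve. Each such curve contains arcs in both $\dOm_+$ and $\dOm_-$, because the $t$-component of its normal has the sign of $m$, has finitely many zeros, and has integral zero. Where two arcs of opposite sign meet, continuity of $f$ gives $e^f=e^{-f}$. Therefore $\Psi=0$, and so $f=0$, on $\partial\Om_{\theta_0}$. These curves fill a dense subset of $\dOm$, so
\[
\gamma_1=\gamma_2\quad\text{on }\dOm.
\]

\subsection{The Interior}

Now $\gamma_1^{-1/2}v_j$ and $\gamma_2^{-1/2}v_j$ have the same trace. So \eqref{liouville} and \eqref{data} give $B_{Q_1}(v_1,v_2)=B_{Q_2}(v_1,v_2)$, which is the partial data form of the identity in \cite{B}. In other words $Q(c_1c_2)=0$, where
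\[
Q(\phi)=(Q_1-Q_2)(\phi)=\int_\Om\big(-\grad f\cdot\grad\phi+\phi\,(W_1+W_2)\cdot\grad f\big)\,dV.
\]
By \eqref{Qbound}, \eqref{lbounds} and both parts of Proposition \ref{cgo}, the terms containing a remainder are negligible. Hence
\begin{equation}\label{interior}
Q(a_1a_2)-Q(\ell_1a_2+a_1\ell_2)\quad\text{is negligible.}
\end{equation}
By \eqref{lbounds} and \eqref{lint},
\[
Q(\ell_1a_2+a_1\ell_2)=\int_{\dOm}a_1a_2\int_0^\infty\partial_df(y,h\tau)\,\kappa e^{-\kappa\tau}\,d\tau\,dS+O(h),
\]
where $\kappa=\pm2\partial_\nu z$ on $\dOm_\pm$.

Since $f$ is only Lipschitz, this need not converge as $h\to0$. But its average is asymptotically independent of $\kappa$. Let $g_\eta(y)=\Av_\eta\,\partial_df(y,\cdot)$. A change of variables shows that
\[
\big|\Av_\eta\,\partial_df(y,\tau\,\cdot)-g_\eta(y)\big|\lesssim\frac{|\log\tau|}{|\log\eta|}.
\]
Moreover $\int_0^\infty\kappa e^{-\kappa\tau}d\tau=1$, and $|a_1|\int_0^\infty|\log\tau|e^{-2|m|\tau}d\tau$ is bounded. So
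\[
\Av_\eta Q(\ell_1a_2+a_1\ell_2)=\int_{\dOm}g_\eta\,a_1a_2\,dS+o(1).
\]
The functions $g_\eta$ are uniformly bounded and do not depend on $\omega$ or the amplitudes. Let $g\in L^\infty(\dOm)$ be a weak-$*$ limit along a sequence $\eta\to0$, and set
\[
\tilde Q(\phi)=Q(\phi)-\int_{\dOm}g\phi\,dS.
\]
This functional is continuous on $W^{1,1}(\Om)$, and \eqref{interior} gives $\tilde Q(a_1a_2)=0$. By Lemma \ref{amps} and a partition of unity, for almost every $\omega$,
\begin{equation}\label{moments}
\tilde Q\big(J^{-1}b(\theta)z^k\big)=0,\qquad k=0,1,2,\dots,
\end{equation}
whenever $b$ is smooth and vanishes near $C_\omega$.

We claim that $\tilde Q=0$. In the rest of this section Sobolev spaces carry their usual norms. Write $x=(x',x_n)$ and $p=x'/x_n\in\R^{n-1}$. The projection of $p$ onto $\omega^\perp\subset\R^{n-1}$ is $\theta'/\theta_n$, which we may use as a coordinate in place of $\theta$. Also $J^{-1}=\theta_n^{n-2}(1+|p|^2)^{(n-2)/2}$. Define compactly supported distributions $q_k\in H^{-1}(\R^{n-1})$ by
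\[
q_k(\psi)=\tilde Q\big(t^k(1+|p|^2)^{(n-2)/2}\psi(p)\big).
\]
Suppose $q_j=0$ for all $j<k$. Since $s$ is a function of $p$, we can then replace $z^k$ by $t^k$ in \eqref{moments}. This says that the pushforward $q_{k,\omega}$ of $q_k$ to $\omega^\perp$ is supported in $C_\omega$.

The Fourier transform of $q_{k,\omega}$ is the restriction of $\hat q_k$ to $\omega^\perp$. Therefore
\[
\int_{S^{n-2}}\|q_{k,\omega}\|^2_{H^{-1/2}}\,d\omega=c_n\int_{\R^{n-1}}\frac{|\hat q_k(\xi)|^2}{|\xi|(1+|\xi|^2)^{1/2}}\,d\xi<\infty,
\]
and $q_{k,\omega}\in H^{-1/2}$ for almost every $\omega$. Choose smooth cutoffs $\chi_\e$, equal to $1$ near $C_\omega$ and supported within distance $\e$ of it, with $|\grad\chi_\e|\lesssim\e^{-1}$. Their $L^2$ norms are $O(\e^{1/2})$ and their $H^1$ norms are $O(\e^{-1/2})$. So they are bounded in $H^{1/2}$ and tend weakly to zero there. For any test function $b$ we get $q_{k,\omega}(b)=q_{k,\omega}(\chi_\e b)\to0$. Thus $\hat q_k$ vanishes on almost every hyperplane $\omega^\perp$, and $q_k=0$.

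By induction all $q_k$ vanish. The functions $t^k\psi(p)$ span a dense subspace of $C^1(\Omb)$, so $\tilde Q=0$. Finally take $\phi=(\gamma_1\gamma_2)^{1/2}f$, which vanishes on $\dOm$. Then
\[
0=\tilde Q(\phi)=-\int_\Om(\gamma_1\gamma_2)^{1/2}|\grad f|^2\,dV.
\]
Hence $f=0$, and Theorem \ref{main} follows.

\section{Estimates Near the Boundary}

As in \cite{KSU,DKSU}, we convexify the weight. Let $K\geq1$, and take $h$ so small that $hK(1+\sup_\Om|t|)\leq\frac12$. Put $\alpha=1+hKt$, so that $\frac12\leq\alpha\leq\frac32$. Conjugating $-h^2\Delta$ by $e^{t/h+Kt^2/2}$ gives $P=P_1+P_2$, where
\[
P_1=-h^2\Delta-\alpha^2,\qquad P_2=2\alpha h\partial_t+h^2K.
\]
Until $K$ is fixed in Section 4, all constants are independent of both $h$ and $K$. For $w\in H^2(\Om)\cap H^1_0(\Om)$, set
\[
\E=\E(w)=\|P_1w\|+\|P_2w\|+h\sqrt K\|w\|_{H^1}.
\]
Note that $\|h\partial_tw\|\lesssim\E$. For smooth real $\varphi$, integration by parts gives the Rellich--Morawetz identity
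\begin{multline}\label{rellich}
\Re\int_\Om(-\Delta w)(2\grad\varphi\cdot\grad\bar w+\bar w\Delta\varphi)\,dV\\
=\int_\Om\Big(2\grad^2\varphi(\grad w,\grad\bar w)-\tfrac12|w|^2\Delta^2\varphi\Big)dV-\int_{\dOm}\partial_\nu\varphi\,|\partial_\nu w|^2dS.
\end{multline}

\begin{lemma}\label{hardy}
For $w\in H^2(\Om)\cap H^1_0(\Om)$,
\[
h^{1/2}\|\s^2w\|+\|\s^3mw\|\lesssim\E.
\]
\end{lemma}

\begin{proof}
Put $I_1=\|\s^2w\|^2$ and $I_2=\|\s h\partial_dw\|^2$. We will use that $h\grad\s=-\s^2\grad d$, and that $\s=O(h)$ wherever $|\grad d|\neq1$.

Take $\varphi=d-h\log(1+d/h)$. Then $\grad\varphi=(1-\s)\grad d$ vanishes on $\dOm$, and
\[
\grad^2\varphi=h^{-1}\s^2\,\grad d\otimes\grad d+O(1),\qquad \Delta^2\varphi=6h^{-3}\s^4+O(h^{-2}).
\]
After multiplication by $h^2$, the right side of \eqref{rellich} is $h^{-1}(2I_2-3I_1)+O(\|w\|_{H^1}^2)$. On the left write $-h^2\Delta w=P_1w+\alpha^2w$. The first part contributes $O(h^{-1}\|P_1w\|\|w\|_{H^1})$. The second contributes
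\[
\int_\Om\alpha^2\operatorname{div}(|w|^2\grad\varphi)\,dV=O(\|w\|^2).
\]
Thus $2I_2-3I_1\lesssim h^{-1}\E^2$. Next, integrating $h\operatorname{div}(\s^3|w|^2\grad d)$ over $\Om$ gives
\[
3I_1\leq2\sqrt{I_1I_2}+Ch\|w\|^2\leq I_1+I_2+Ch\|w\|^2.
\]
So $I_1\leq2I_2-3I_1+2Ch\|w\|^2\lesssim h^{-1}\E^2$, which bounds the first term.

For the second, integrate $h\partial_t(\s^4m|w|^2)$ over $\Om$, and use $h\partial_t\s=\s^2m$. This gives
\[
4\|\s^{5/2}mw\|^2\leq ChI_1+2\|\s^{5/2}mw\|\,\|h\partial_tw\|.
\]
Hence $\|\s^3mw\|\leq\|\s^{5/2}mw\|\lesssim\E$.
\end{proof}

The next lemma supplies the test function that will control the boundary term. Write $m_+=\max(m,0)$.

\begin{lemma}\label{test}
For $w\in H^2(\Om)\cap H^1_0(\Om)$ we have $h^{1/2}\|\s^2w\|_{H^1}\lesssim\E$. Moreover, the function
\[
r_w=-\s^3m_+h\partial_d\bar w
\]
belongs to $V_+$, has trace $m_+h\partial_\nu\bar w$, and satisfies $\|r_w\|_{H^1}\lesssim\E$.
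\end{lemma}

\begin{proof}
Let $\varrho$ be either $\s^2$ or $\s^3m$. In both cases $|h\grad\varrho|+|h^2\grad^2\varrho|\lesssim|\varrho|+h$. So $u=\varrho w$ satisfies
\[
\|h^2\Delta u\|\lesssim\|u\|+\|h\grad u\|+\E.
\]
Since $u$ vanishes on $\dOm$, we have $\|h\grad u\|^2\leq\|u\|\|h^2\Delta u\|$ and $\|h^2\grad^2u\|\lesssim\|h^2\Delta u\|+\|u\|$. Combining these and expanding the derivatives of $u$ gives
\[
\|\varrho h\grad w\|+\|\varrho h^2\grad^2w\|\lesssim\|\varrho w\|+\E.
\]
Both bounds now follow from Lemma \ref{hardy}, because $m_+$ is Lipschitz and $m_+\leq|m|$.

If $m_+$ is replaced by $(m-\e)_+$ in the definition of $r_w$, the trace becomes compactly supported in $\dOm_+$. These functions converge to $r_w$ in $H^1$ as $\e\to0$, by dominated convergence. So $r_w\in V_+$.
\end{proof}

\section{Proof of Theorem \ref{carleman}}

We treat the upper sign. The other case follows on replacing $t$ by $-t$. Define
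\[
B_K(r,w)=\int_\Om(h\grad r+\alpha r\grad t)\cdot(h\grad w-\alpha w\grad t)\,dV,
\]
and let $\|w\|_K$ be the norm of $B_K(\cdot,w)$ as a functional on $V_+$.

\subsection{The Estimate for Regular Functions}

Let $w\in H^2(\Om)\cap H^1_0(\Om)$. Apply \eqref{rellich} with $\varphi=t+hKt^2/2$, and note that $2\Re(-\alpha^2w,P_2w)=4h^2K\|\alpha w\|^2$. This gives
\begin{multline*}
\|Pw\|^2=\|P_1w\|^2+\|P_2w\|^2+4h^2K\big(\|h\partial_tw\|^2+\|\alpha w\|^2\big)\\
-2h\int_{\dOm}\alpha m|h\partial_\nu w|^2dS.
\end{multline*}
Since $\|h\grad w\|^2=(P_1w,w)+\|\alpha w\|^2$ and $h^2K\leq1$, it follows that
\[
\E^2\lesssim\|Pw\|^2+h\int_{\dOm}m_+|h\partial_\nu w|^2dS.
\]
By Green's formula and Lemma \ref{test},
\[
h\int_{\dOm}m_+|h\partial_\nu w|^2dS=B_K(r_w,w)-\int_\Om r_wPw\,dV\lesssim\big(\|w\|_K+\|Pw\|\big)\E.
\]
Therefore
\begin{equation}\label{unshifted}
\E(w)\lesssim\|Pw\|+\|w\|_K.
\end{equation}

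\subsection{Shifting the Sobolev Index}

Now let $w\in H^1_0(\Om)$. For every $u\in H^1_0(\Om)$ we have
\[
\Re B_K(\bar u,u)+4\|u\|^2=\|h\grad u\|^2-\|\alpha u\|^2+4\|u\|^2\geq\|u\|_{H^1}^2.
\]
By the Lax--Milgram theorem there is $w_0\in H^1_0(\Om)$ such that
\[
B_K(r,w_0)+4\int_\Om rw_0\,dV=B_K(r,w)\qquad\text{for all }r\in H^1_0(\Om).
\]
Since $H^1_0(\Om)\subset V_+$, it satisfies $\|w_0\|_{H^1}\leq\|w\|_K$.

The function $w_1=w-w_0$ obeys the same boundary condition as $w$, and solves $Pw_1=4w_0$. So it lies in $H^2(\Om)$. Also $\|w_1\|_K\lesssim\|w\|_K$, and \eqref{unshifted} gives $\E(w_1)\lesssim\|w\|_K$. Using Lemma \ref{test} for $w_1$, and the $H^1$ bound for $w_0$, we conclude that
\begin{equation}\label{shifted}
h\sqrt K\|w\|_{H^1}+h^{1/2}\|\s^2w\|_{H^1}+\|P_1w\|_{H^{-1}}\lesssim\|w\|_K.
\end{equation}

\subsection{Adding the Potential}

We have
\[
B_K(r,w)+h^2Q(rw)=B_Q^+\big(e^{Kt^2/2}r,\,e^{-Kt^2/2}w\big).
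\]
By \eqref{Qbound}, adding $h^2Q(rw)$ to $B_K$ changes $\|w\|_K$ by at most $C_Qh\|w\|_{H^1}$, with $C_Q$ independent of $K$. Fix $K$ so large that this is absorbed by the left side of \eqref{shifted}. The factors $e^{\pm Kt^2/2}$ are then fixed smooth functions, which preserve $V_+$ and $H^1_0(\Om)$. Commuting them with $h^2\Delta$, and replacing $\alpha^2$ by $1$, produces errors of size $O(h\|w\|_{H^1})$, and this quantity is already controlled. This proves \eqref{carl}.

\section{Averaging}

Choose $T>0$ and a spherical cap $D$, compactly contained in $\{x_n>0\}$, such that $\Om\subset M:=(-T,T)\times D$. We work in either of two settings:
\begin{itemize}
\item on $\Om$, with $\V=H^1_0(\Om)$;
\item on $M$, with $\V$ the space of $H^1$ functions which are antiperiodic in $t$ and vanish on $(-T,T)\times\partial D$, as in \cite{H}.
\end{itemize}
Let $H$ be the strictly positive self-adjoint realization of $-\Delta$ with form domain $\V$. Put
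\[
X=(1+h^2H)^{1/2},\qquad Y=|h^2H-1|.
\]
Functions act on $\V$ through the bilinear pairing, and $H$ commutes with complex conjugation. The norms $\|Xu\|$ and $\|X^{-1}u\|$ are the $H^1$ norm on $\V$ and its dual norm.

On $M$, the form $B_0^\pm$ corresponds to the operator $P^\pm=h^2H-1\mp2h\partial_t$. The operators $H$ and $\partial_t$ have a common orthonormal eigenbasis, and the eigenvalues of $\partial_t$ are $i\pi(k+\frac12)/T$, $k\in\mathbb{Z}$. So in this basis
\begin{equation}\label{symbol}
|P^\pm|\gtrsim Y+h.
\end{equation}

Let $U=e^{\pm is/h}$, with either sign. It preserves $\V$ and is uniformly bounded on $H^1$. Since $|\grad s|=1$,
\[
U^{-1}(h^2H-1)U=hA_h,\qquad A_h=hH+A,\qquad A=\mp i(2\grad s\cdot\grad+\Delta s).
\]
Here $A$ is symmetric on $\V$ and does not depend on $h$.

\begin{lemma}\label{spectral}
For $F_0\in\V^*$ and $\lambda>0$,
\[
\int_0^\infty\|(A_h-i\lambda)^{-1}F_0\|^2\,dh\leq\frac\pi\lambda\|H^{-1/2}F_0\|^2.
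\]
\end{lemma}

\begin{proof}
The operator $L=H^{-1/2}(A-i\lambda)H^{-1/2}$ is bounded on $L^2$, and $\Im(Lu,u)=-\lambda\|H^{-1/2}u\|^2$. Let $u_0=H^{-1/2}F_0$ and $u(\tau)=e^{-i\tau L}u_0$. Then $\frac{d}{d\tau}\|u\|^2=-2\lambda\|H^{-1/2}u\|^2$, so
\[
\int_0^\infty\|H^{-1/2}u(\tau)\|^2d\tau\leq\frac{\|u_0\|^2}{2\lambda}.
\]
Plancherel's theorem, applied to $e^{-\e\tau}H^{-1/2}u(\tau)$ on $\tau>0$, gives
\[
\int_\R\|H^{-1/2}(h-i\e+L)^{-1}u_0\|^2\,dh\leq\frac\pi\lambda\|u_0\|^2.
\]
For $h>0$, the map $A_h-i\lambda=H^{1/2}(h+L)H^{1/2}$ is an isomorphism from $\V$ to $\V^*$, so $h+L$ is invertible. Let $\e\to0$ and use Fatou's lemma.
\end{proof}

Given a potential $Q$ and $a\in C^\infty(\Omb)$, define functionals on $\V$ by
\begin{equation}\label{source}
F_0(w)=Q(aw),\qquad F(w)=h^2Q(Uaw).
\end{equation}
Thus $F=h^2UF_0$. The functional $F_0$ is independent of $h$, and $\|H^{-1/2}F_0\|\lesssim\|W\|+\|W_0\|$. For $0<\delta\leq1$, set
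\[
N_\delta(h)=h^{-1/2}\|X(Y+h/\delta)^{-1}F\|,\qquad \Xi(h)=h^{-1}\|(Y+h)^{-1/2}F\|.
\]

\begin{lemma}\label{average}
In either setting, $\Xi^2$ is negligible, and uniformly in $\delta$,
\begin{equation}\label{Nbound}
\int_0^\delta N_\delta(h)^2\,\frac{dh}h\lesssim\delta\,(\|W\|+\|W_0\|)^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mu=\|H^{-1/2}F_0\|$. Then $\|X^{-1}F\|\lesssim h^2\|X^{-1}F_0\|\leq h\mu$. On the spectral subspace $h^2H>2$ we have $Y\simeq X^2$. So this subspace contributes $O(h\mu^2)$ to $N_\delta^2$, and $O(\mu^2)$ to $\Xi^2$. On the complementary subspace $X$ is bounded, and conjugating by $U$ turns $Y$ into $h|A_h|$. Hence
\[
N_\delta^2\lesssim h\|(A_h-i/\delta)^{-1}F_0\|^2+h\mu^2,
\]
and \eqref{Nbound} follows from Lemma \ref{spectral}.

Now let $h\geq\eta$. On the complementary subspace $|A_h|\leq1/\eta$. For real $x$ with $|x|\leq1/\eta$,
\[
\frac1{|x|+1}\lesssim\sum_{1\leq2^j\leq1/\eta}\frac{2^j}{x^2+4^j}.
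\]
Therefore
\[
\Xi^2\lesssim\mu^2+h\sum_{1\leq2^j\leq1/\eta}2^j\|(A_h-i2^j)^{-1}F_0\|^2.
\]
By Lemma \ref{spectral}, each term of the sum contributes $O(\mu^2)$ to the integral against $dh/h$. Thus $\Av_\eta\Xi^2\lesssim\mu^2$ for small $\eta$, and this holds for every $F_0\in\V^*$. If $F_0\in L^2$, then $\Xi^2\leq h\|F_0\|^2$, so $\Av_\eta\Xi^2\to0$. Since $L^2$ is dense in $\V^*$, the same is true for every $F_0$.
\end{proof}

The last lemma gains a factor $h^{1/2}$ over \eqref{Qbound}, on average, for approximate solutions in $\Om$. It requires no boundary condition.

\begin{lemma}\label{cross}
Fix a potential $Q$, a function $a\in C^\infty(\Omb)$, and the sign in $U$. There is a measurable function $Z(h)$, with $\Av_\eta Z^2$ bounded as $\eta\to0$, which has the following property. If $\rho\in H^1(\Om)$ satisfies $\|\rho\|_{H^1}\leq\e$ and, for one choice of sign,
\[
|B_0^\pm(\rho,w)|\leq\e\big(h\|w\|_{H^1}+\|\s^2w\|_{H^1}\big)\qquad\text{for all }w\in H^1_0(\Om),
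\]
then $|Q(Ua\rho)|\lesssim h^{-1/2}Z(h)\,\e$.
\end{lemma}

\begin{proof}
Let $\delta_k=2^{-k}$, $k\geq0$. Take a dyadic partition of unity $\chi_k=\psi(d/\delta_k)$ on $\Om$, with $\chi_k$ supported in $\Om_k=\{\delta_k/2<d<2\delta_k\}$. Let $\chi_*=\sum_{\delta_k<h}\chi_k$. Then $\|Ua\chi_*\|_{H^1}\lesssim h^{1/2}$, so \eqref{Qbound} gives
\[
|Q(Ua\chi_*\rho)|\lesssim h^{-1/2}\e.
\]

For $\delta_k\geq h$ we work on $M$, and regard $\rho_k=\chi_k\rho$ as an element of $\V$. For $w\in\V$, the product rule gives
\[
|B_0^\pm(\rho_k,w)-B_0^\pm(\rho,\chi_kw)|\lesssim\frac h{\delta_k}\|\rho\|_{H^1(\Om_k)}\|w\|_{H^1}.
\]
The hypothesis applies to $\chi_kw$, and $\s\lesssim h/\delta_k$ on $\Om_k$. So
\[
\|X^{-1}P^\pm\rho_k\|\lesssim\frac h{\delta_k}\e_k,\qquad \e_k:=\|\rho\|_{H^1(\Om_k)}+\e\Big(\delta_k+\frac h{\delta_k}\Big).
\]
Note that $\sum_{\delta_k\geq h}\e_k^2\lesssim\e^2$. By \eqref{symbol},
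\[
\|X^{-1}(Y+h/\delta_k)\rho_k\|\lesssim\frac h{\delta_k}\e_k.
\]

Restrict the coefficients $W,W_0$ of $Q$ to $\Om_k$. This does not change $Q(Ua\rho_k)$, and the restricted coefficients have $L^2$ norm $O(\delta_k^{1/2})$. Let $N^{(k)}$ be the function $N_{\delta_k}$ for the restricted potential. By \eqref{source} and the last estimate,
\[
|Q(Ua\rho_k)|\lesssim h^{-1/2}\delta_k^{-1}N^{(k)}(h)\,\e_k.
\]
Summing over $k$ with Cauchy--Schwarz gives the desired bound, with
\[
Z(h)^2=1+\sum_{\delta_k\geq h}\delta_k^{-2}N^{(k)}(h)^2.
\]
By \eqref{Nbound}, each term of the sum has integral $O(1)$ against $dh/h$ over $0<h\leq\delta_k$. Only $O(|\log\eta|)$ terms occur for $h\geq\eta$. So $\Av_\eta Z^2$ is bounded.
\end{proof}

\section{Complex Geometrical Optics Solutions}

We begin by converting Theorem \ref{carleman} into an existence result.

\begin{lemma}\label{solve}
Let $0<h<h_0$, and let $\Phi$ be a linear functional on $H^1_0(\Om)$ with $|\Phi(w)|\leq\e\|w\|_\pm$. Then there exists $R\in V_\pm$ with $\|R\|_{H^1}\leq\e$ and
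\[
B_Q^\pm(R,w)=\Phi(w)\qquad\text{for all }w\in H^1_0(\Om).
\]
\end{lemma}

\begin{proof}
By Theorem \ref{carleman}, the map $w\mapsto B_Q^\pm(\cdot,w)$ from $H^1_0(\Om)$ to $V_\pm^*$ is injective. So $\Phi$ defines a functional of norm at most $\e$ on its range. Extend it to $V_\pm^*$ by Hahn--Banach. Since $V_\pm$ is reflexive, the extension is evaluation at some $R\in V_\pm$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cgo}]
Let $U=e^{\pm is/h}$, with the sign in the statement. The trace of $a-\ell$ is $1_{\dOm_\pm}a$. This vanishes to sixth order on $\Sigma$, so it is a $C^1$ limit of functions compactly supported in $\dOm_\pm$. Thus $a-\ell\in V_\pm$.

We first estimate the error made by $a-\ell$. We have
\[
e^{\mp z/h}(-h^2\Delta)e^{\pm z/h}=-h^2\Delta\mp h(2\grad z\cdot\grad+\Delta z).
\]
By \eqref{transport}, this operator sends $a$ to $-h^2\Delta a$. The layer is a reflected wave, of the kind used in \cite{KSU}. Its phase $\varphi=\kappa d$ satisfies
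\[
-\grad\varphi\cdot\grad\varphi\pm2\grad z\cdot\grad\varphi=-\kappa^2\mp2\kappa\,\partial_\nu z+O(d)=O(d).
\]
So the operator sends $\ell$ to a function bounded by
\[
C\big(d\,|m(y)|^6+h|m(y)|^4\big)e^{-2|m(y)|d/h}\lesssim h\s^4.
\]
By \eqref{lbounds} we also have $|h^2Q(U\ell w)|\lesssim h\int\s^4(|w|+|h\grad w|)\,dV$. Since $\|\s^2\|\lesssim h^{1/2}$, it follows that for $w\in H^1_0(\Om)$,
\[
B_Q^\pm(U(a-\ell),w)=F(w)+F_1(w),
\]
where $F$ is given by \eqref{source} and
\begin{equation}\label{F1}
|F_1(w)|\lesssim h^2\|w\|+h^{3/2}\|\s^2w\|_{H^1}.
\end{equation}

Write $N^\Om$ and $N^M$ for the function $N_1$ in the two settings of Section 5, and put
\[
e(h)=N^\Om(h)+N^M(h)+h^{1/2}.
\]
By \eqref{Nbound}, $\int_0^{h_0}e^2\,dh/h<\infty$, so $e^2$ is negligible. Theorem \ref{carleman} gives $|F_1(w)|\lesssim h\|w\|_\pm$, and also
\[
|F(w)|\leq h^{1/2}N^\Om\,\|X^{-1}(Y+h)w\|\lesssim h^{1/2}N^\Om\,\|w\|_\pm.
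\]
By Lemma \ref{solve}, there is $R\in V_\pm$ with
\[
B_Q^\pm(R,w)=-F(w)-F_1(w),\qquad \|R\|_{H^1}\lesssim h^{1/2}e(h).
\]
Set $r=U^{-1}R$. Then $v=e^{\pm z/h}(a-\ell+r)$ is a solution in $V_\pm$, and (i) holds.

To prove (ii), we compare $R$ with a solution on $M$. Regard $F$ as a functional on $M$, and let $S=-(P^\pm)^{-1}F$. By \eqref{symbol},
\[
\|S\|_{H^1}\lesssim h^{1/2}N^M,\qquad \|(Y+h)^{1/2}S\|\lesssim h\,\Xi.
\]
Let $F'$ and $\Xi'$ be defined on $M$ using $Q'$, $a'$ and $U^{-1}$ in place of $Q$, $a$ and $U$. Then
\[
|Q'(U^{-1}a'S)|=h^{-2}|F'(S)|\lesssim\Xi\,\Xi',
\]
which is negligible by Lemma \ref{average}.

It remains to treat $\rho=R-S|_\Om$. For $w\in H^1_0(\Om)$,
\[
B_0^\pm(\rho,w)=-h^2Q(Rw)-F_1(w).
\]
By \eqref{Qbound} and \eqref{F1}, the hypotheses of Lemma \ref{cross} hold with $\e=Ch^{1/2}e(h)$. Applying that lemma to $Q'$, $a'$ and $U^{-1}$ gives
\[
|Q'(U^{-1}a'\rho)|\lesssim Z(h)e(h).
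\]
This is negligible, because $\Av_\eta(Ze)\leq(\Av_\eta Z^2)^{1/2}(\Av_\eta e^2)^{1/2}\to0$. Since $a'r=U^{-1}a'(S+\rho)$, this proves (ii).
\end{proof}

\end{document}
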